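\documentclass[11pt]{article}
\usepackage[a4paper,margin=29mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\str}{\operatorname{str}}
\newcommand{\irk}{\operatorname{irk}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\codim}{\operatorname{codim}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{theoremD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
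\newtheorem{remark}[theorem]{Remark}

\title{A Strength Criterion for Mild Pro-$p$ Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_1,\ldots,f_r$ be homogeneous elements of a free associative
algebra. The strength of such an element is the least number of products
of elements of lower degree needed to write it. We prove that
$f_1,\ldots,f_r$ are strongly free as soon as every nontrivial linear
combination of them has strength greater than $r$. This is a
noncommutative form of the Ananyan--Hochster theorem on regular sequences,
with a bound that does not depend on the degrees. It follows from a
local-to-global principle: a finitely presented connected graded algebra
satisfies Sylvester's law of nullity if and only if the law holds for
certain matrices of defining relations, of size at most $r\times r$.

A pro-$p$ group whose initial relations satisfy the criterion is mild, of
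cohomological dimension two, and coherent. Its nontrivial finitely
generated closed subgroups have positive deficiency, and those with few
generators are free. For example, any seventeen elements generate a free
pro-$37$ subgroup of the Galois group of the maximal pro-$37$ extension of
$\mathbb Q(\mu_{37})$ unramified outside $37$.
\end{abstract}

{\small\setcounter{tocdepth}{1}\tableofcontents}

\section{Introduction}

Let $p$ be a prime and let $G$ be a finitely presented pro-$p$ group. When
$G$ is a Galois group, one usually knows only the lowest homogeneous parts
of its relators, their \emph{initial forms}. Labute's theory of mild groups
\cite{Labute06} draws conclusions from this information alone. The group is
\emph{mild} if it has a presentation whose initial forms are strongly free
in the sense of Anick \cite{Anick82}, and then $\cd G=2$
\cite{Labute06,Gaertner}.

Strong freeness is a condition in infinitely many degrees. The criteria of
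Labute \cite{Labute06}, Schmidt \cite{Schmidt}, G\"artner \cite{Gaertner}
and Efrat \cite{Efrat} establish it from special coordinates, in which the
leading words of the relations do not overlap. Vogel \cite{Vogel26} recently
obtained such coordinates from a rank condition on triple Massey products,
and so found mild $p$-class tower groups of imaginary quadratic fields.

For a single relation no special coordinates are needed. Labute
\cite{Labute67} showed that a one-relator pro-$p$ group has cohomological
dimension two unless its relator is close to a $p$-th power. For an
associative algebra with one homogeneous relation, irreducibility of the
relation suffices; this goes back to Gerasimov \cite{Gerasimov}, Backelin
\cite{Backelin} and Dicks \cite{Dicks}. In this paper we extend these
results to any number of relations. The extension also controls the closed
subgroups of $G$, which mildness alone does not do.

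\subsection*{Strength and the algebraic problem}

Let $k$ be a field with algebraic closure $\bar k$, let
$A=k\langle X_1,\ldots,X_d\rangle$ with variables of positive degrees, and
let $A_+$ be the ideal generated by the variables. Let
$f_1,\ldots,f_r\in A_+^2$ be homogeneous, $r\ge1$, and put
\[
  I=(f_1,\ldots,f_r),\qquad B=A/I,\qquad J=A_+I+IA_+ .
\]
The \emph{strength} of a homogeneous $f\in A_+^2$ is the least $n$ such that
\[
  f\equiv a_1b_1+\cdots+a_nb_n \pmod J
\]
with homogeneous $a_j,b_j\in A_+$. The \emph{collective strength} of
$f_1,\ldots,f_r$ is the least strength, over $\bar k$, of a nontrivial
$\bar k$-linear combination of those $f_i$ that have some common degree.
If all $f_i$ have the same degree, then $J$ vanishes in that degree and
the congruence is an equality. For quadratic relations the strength is the
rank of the coefficient matrix.

\begin{theoremA}[Strength criterion]
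If the collective strength of $f_1,\ldots,f_r$ is greater than $r$, then
$f_1,\ldots,f_r$ are strongly free, and $B$ is a graded coherent domain of
global dimension two.
\end{theoremA}

The numbered version is Theorem~\ref{thm:strength}. The term strength is
taken from Ananyan--Hochster \cite{AH}, who proved that commutative forms
of large collective strength are a regular sequence. Their bound depends
on the number of forms and on their degrees. Ours is $r+1$ in all degrees,
and the theorem is false with $r$ in place of $r+1$
(Remark~\ref{rem:sharp}).

Theorem~A comes from an exact statement. Call a homogeneous $w\times c$
matrix $\Phi$ with entries in the span of the $f_i$ a \emph{relation
matrix} if no invertible scalar row and column operations produce a zero
entry. Such a matrix has at most $r$ rows and columns. A factorization
$\Phi\equiv PQ$ becomes an equation $PQ=0$ over $B$, and Sylvester's law of
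nullity suggests that its inner dimension should be at least $w+c$.

\begin{theoremB}[Local-to-global principle]
Assume that $f_1,\ldots,f_r$ generate $I$ minimally. The following are
equivalent.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If a $w\times c$ relation matrix is congruent modulo $J$ to a product
of homogeneous matrices over $A_+$ of sizes $w\times n$ and $n\times c$,
then $n\ge w+c$.
\item $B$ is a graded Sylvester domain: if homogeneous matrices $P,Q$ over
$B$ of sizes $w\times n$ and $n\times c$ satisfy $PQ=0$, then their inner
ranks add up to at most $n$.
\end{enumerate}
These conditions imply the conclusions of Theorem~A.
\end{theoremB}

This is Theorem~\ref{thm:local-global} together with
Corollary~\ref{cor:free}. Condition~(a) involves no degree beyond those of
the relations, so over a finite field it is a finite test.

For a pro-$p$ group $H$ write $h^i(H)=\dim_{\Fp}H^i(H,\Fp)$. Thus $h^1(H)$
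and $h^2(H)$ are the generator rank and the relation rank.

\begin{theoremC}[Mildness and closed subgroups]
Let $G$ be a finitely generated pro-$p$ group given by a minimal
presentation with $r\ge1$ relators, whose initial forms have collective
strength at least $s>r$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $G$ is mild, and $\cd G=2$.
\item Every finitely generated closed subgroup $H\ne1$ is finitely
presented, and
\[
  h^2(H)\le\frac{r}{s-1}\,\bigl(h^1(H)-1\bigr).
\]
\item Every closed subgroup with fewer than $\min\{s,\,2(s-r)\}$ generators
is a free pro-$p$ group.
\item If the initial forms have the same degree, then $\Fp[[G]]$ is a
Sylvester domain.
\end{enumerate}
\end{theoremC}

The proof is given in Theorems~\ref{thm:groups} and~\ref{thm:complete}. As
a special case, $\cd G=2$ whenever $h^2(G)\geq 1$ and every nonzero linear
form on $H^2(G,\Fp)\otimes\overline{\mathbb F}_p$ turns the cup product
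into a bilinear form of rank greater than $h^2(G)$. There is a similar
statement for Massey products (Corollary~\ref{cor:massey}).

Parts (ii) and (iii) are analogues, for pro-$p$ groups with several
relators, of theorems of Louder--Wilton on discrete one-relator groups
\cite{LW22,LW24}, with strength in the role of primitivity rank. The
inequality at the centre of our proof is a linear version of their
negative immersions and of Wise's non-positive immersions \cite{Wise}.
Jaikin-Zapirain and Souza \cite{JS} proved the conclusion of (iv) for
finitely generated torsion-free groups that are virtually
free-by-$\mathbb Z_p$, by a different method.

The cup product computed by McCallum--Sharifi \cite{MS} gives an arithmetic
application. For an irregular pair $(p,\kappa)$ they define
$(p-1)/2$ values $e_{a,\kappa}\in\Fp$ of a pairing on cyclotomic $p$-units.

\begin{theoremD}[Cyclotomic fields]
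Let $p$ be an irregular prime satisfying Vandiver's conjecture, with index
of irregularity $i$, and let $G$ be the Galois group of the maximal
pro-$p$ extension of $\mathbb Q(\mu_p)$ unramified outside $p$. Suppose that
for every irregular pair $(p,\kappa)$ at least $\nu$ of the $e_{a,\kappa}$
are nonzero, where $\nu\ge2i^2$. Then every closed subgroup of $G$ with
fewer than $\nu/i$ generators is free. For $p=37$, every closed subgroup
with at most $17$ generators is free.
\end{theoremD}

The results have a definite limit. Condition~(a) forces $r<d$, whereas a
$p$-class tower group has at least as many relations as generators. In
particular, we do not decide whether, for an odd prime $p$, infinitely many
imaginary quadratic fields have a mild $p$-class tower group.
Section~\ref{subsec:towers} explains how close the criterion comes to
these groups.

\subsection*{Organization and notation}

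Section~\ref{sec:strength} introduces a three-term complex and the relation
matrices. Section~\ref{sec:cycles} proves Theorems~A and~B. The key step is
Lemma~\ref{lem:piece}: a minimal submodule that carries a cycle of the
complex is governed by a relation matrix. Section~\ref{sec:groups} passes
to pro-$p$ groups, and Section~\ref{sec:galois} treats Galois groups.

Modules are left modules unless stated otherwise. Graded modules are
bounded below and have finite-dimensional components. A matrix is
\emph{homogeneous} if its rows and columns carry degrees $\alpha_u$ and
$\beta_v$ such that the $(u,v)$ entry has degree $\alpha_u-\beta_v$. In a
product, the column degrees of the first factor are the row degrees of the
second. The \emph{inner rank} $\irk P$ is the least inner dimension of a
factorization of $P$; over a graded ring we use homogeneous factorizations.

\section{Strength and matrices of relations}\label{sec:strength}

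We keep the notation $A,I,B,J$ of the introduction, and let $V$ and $R$ be
the spans of the $X_j$ and of the $f_i$. In Sections~\ref{sec:strength}
and~\ref{sec:cycles} we assume that the $f_i$ are linearly independent
modulo $J$, that is, that they generate $I$ minimally. This is automatic
when the collective strength is positive.

\subsection{The complex of a presentation}

Every $f\in A_+$ is uniquely of the form $f=\sum_jX_j\,\partial_jf$. For a
graded $B$-module $Y$ consider the complex
\begin{equation}\label{eq:complex}
  C(Y):\qquad R\otimes Y\longrightarrow V\otimes Y\longrightarrow Y
\end{equation}
in homological degrees $2,1,0$, with differentials
\[
  f\otimes y\longmapsto\sum_jX_j\otimes(\partial_jf)y,
  \qquad X_j\otimes y\longmapsto X_jy .
\]
Write $H_i(Y)$ for its homology. Short exact sequences of modules give long
exact sequences. An element $z=\sum_if_i\otimes y_i$ of $H_2(Y)$ is called a
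\emph{cycle}, and the $y_i$ are its \emph{coordinates}. For a submodule
$Y_0\subseteq Y$, the space $H_2(Y_0)$ consists of the cycles of $Y$ whose
coordinates lie in $Y_0$.

Recall that $f_1,\ldots,f_r$ are \emph{strongly free} if
\[
  \Hilb_B(t)\cdot\Bigl(1-\sum_jt^{\deg X_j}+\sum_it^{\deg f_i}\Bigr)=1 .
\]

\begin{lemma}\label{lem:tor}
We have $H_i(Y)=\Tor_i^B(k,Y)$ for $i=0,1$. The $f_i$ are strongly free if
and only if $H_2(B)=0$. In that case $H_2(Y)=\Tor^B_2(k,Y)$, and $B$ has
global dimension two.
\end{lemma}

\begin{proof}
The kernel of $V\otimes B=A_+/A_+I\to B$ is $I/A_+I$, which is generated by
$R$ as a right module. So $C(B)$ is the beginning of a free resolution of
the right module $k$, and $C(Y)=C(B)\otimes_BY$. Taking Euler
characteristics shows that the product displayed above equals
$1+\Hilb_{H_2(B)}(t)$. If $H_2(B)=0$, then $C(B)$ is a minimal resolution
of $k$ of length two.
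\end{proof}

For an integer $N$ put
\[
  b_i^N(Y)=\dim_kH_i(Y)_{\le N},\qquad
  \chi^N(Y)=b_0^N(Y)-b_1^N(Y)+b_2^N(Y).
\]
These numbers are finite and unchanged by extension of $k$. The function
$\chi^N$ is additive in short exact sequences.

\subsection{Relation matrices}

\begin{definition}[Relation matrix]
A \emph{relation matrix} is a homogeneous $w\times c$ matrix $\Phi$ with
entries in $R$, where $w,c\ge1$, such that $\xi\Phi\eta\ne0$ for all nonzero
rows $\xi\in k^w$ and nonzero columns $\eta\in k^c$. Its \emph{strength}
$\str\Phi$ is the least $n$ for which $\Phi\equiv PQ\pmod J$ with
homogeneous matrices $P,Q$ over $A_+$ of sizes $w\times n$ and $n\times c$.
\end{definition}

The nonvanishing condition is the one Eisenbud calls $1$-genericity
\cite{Eisenbud}. It is enough to check it for homogeneous $\xi$ and $\eta$.
Indeed, the top component of $\xi\Phi\eta$ comes from the part of $\xi$ with
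largest $\alpha_u$ and the part of $\eta$ with smallest $\beta_v$.

\begin{definition}[Sylvester condition]
Let $\lambda\ge1$ be real. The relations satisfy $(\mathrm S_\lambda)$ if
\[
  \str\Phi\ge\lambda w+c
\]
for every $w\times c$ relation matrix $\Phi$. We write $(\mathrm S)$ for
$(\mathrm S_1)$; this is condition~(a) of Theorem~B.
\end{definition}

\begin{lemma}\label{lem:size}
A $w\times c$ relation matrix has $w\le r$ and $c\le r$. Suppose that $k$ is
algebraically closed and the collective strength is at least $s>r$. Then
\[
  w+c\le r+1,\qquad \str\Phi\ge s,
\]
and $(\mathrm S_\lambda)$ holds with $\lambda=(s-1)/r$.
\end{lemma}

\begin{proof}
The entries of one row, or of one column, are linearly independent in $R$.
This gives the first claim. The bound on $w+c$ is Hopf's lemma on bilinear
maps: the linear map $k^w\otimes k^c\to R$ defined by $\Phi$ has a kernel
of codimension at most $r$, whose projectivization misses the Segre variety
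of dimension $w+c-2$. Hence $w+c-2<r$. A congruence $\Phi\equiv PQ$ of inner
dimension $n$ writes the nonzero entry $\Phi_{11}$ as a sum of $n$ products,
so $n\ge s$. Finally,
\[
  \lambda w+c\le(\lambda-1)w+r+1\le\lambda r+1=s.\qedhere
\]
\end{proof}

By the first claim, $(\mathrm S)$ also holds if all nonzero homogeneous
elements of $R$ have strength at least $2r$ over $k$ itself.

\section{Cycles and the local-to-global principle}\label{sec:cycles}

\subsection{Minimal submodules carrying a cycle}

\begin{lemma}\label{lem:piece}
Let $Y$ be a graded $B$-module with $b_2^N(Y)>0$. Then there are a nonzero
submodule $Y_0\subseteq Y$, generated in degrees at most $N$, and a
$w\times c$ relation matrix $\Phi$ such that
\[
  b_2^N(Y_0)=w,\qquad b_0^N(Y_0)=c,\qquad b_1^N(Y_0)\ge\str\Phi .
\]
\end{lemma}

\begin{proof}
For a nonzero homogeneous cycle $z$ of degree at most $N$, let $Y(z)$ be the
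submodule generated by its coordinates. It is generated in degrees below
$N$. Choose $z$ with $\dim Y(z)_{\le N}$ minimal and put $Y_0=Y(z)$. If $z'$
is a nonzero homogeneous element of $H_2(Y_0)_{\le N}$, then
$Y(z')\subseteq Y_0$, and minimality gives
\begin{equation}\label{eq:minimal}
  Y(z')=Y_0 .
\end{equation}

Choose a minimal graded surjection $A^{\oplus c}\to Y_0$, so that
$c=b_0^N(Y_0)$. Its kernel $L$ satisfies
$I^{\oplus c}\subseteq L\subseteq A_+^{\oplus c}$. Let $z_1,\ldots,z_w$ be a
homogeneous basis of $H_2(Y_0)_{\le N}$. Lift the $i$-th coordinate of $z_u$
to a homogeneous row $y_{ui}\in A^{\oplus c}$, and let
$\varepsilon_{ui}\in k^c$ be its constant term. Define $\Phi$ to be the
homogeneous matrix with rows
\[
  \Phi_u=\sum_if_i\,\varepsilon_{ui}\qquad(1\le u\le w).
\]

We check that $\Phi$ is a relation matrix. Let $\xi\ne0$ be homogeneous. By
\eqref{eq:minimal} the coordinates of $\sum_u\xi_uz_u$ generate $Y_0$. Hence
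the vectors $v_i=\sum_u\xi_u\varepsilon_{ui}$ span $k^c$. For $\eta\ne0$ some
scalar $v_i\eta$ is therefore nonzero, and
$\xi\Phi\eta=\sum_i(v_i\eta)f_i\ne0$.

It remains to bound the strength. By Lemma~\ref{lem:tor},
\[
  H_1(Y_0)=L/(A_+L+I^{\oplus c}).
\]
Put $n=b_1^N(Y_0)$ and choose homogeneous $q_1,\ldots,q_n\in L$ representing
a basis of $H_1(Y_0)_{\le N}$. Induction on the degree gives
$L_{\le N}\subseteq\sum_\ell Aq_\ell+I^{\oplus c}$. Since $z_u$ is a cycle,
$\sum_i(\partial_jf_i)y_{ui}$ lies in $L_{\le N}$ for every $j$. Multiply by
$X_j$ and sum over $j$. The result is
\[
  \sum_if_iy_{ui}\equiv\sum_{\ell=1}^nP_{u\ell}\,q_\ell
  \pmod{(A_+I)^{\oplus c}}
\]
with homogeneous $P_{u\ell}\in A_+$. The left side is congruent to $\Phi_u$
modulo $(IA_+)^{\oplus c}$, and the entries of the $q_\ell$ lie in $A_+$.
Thus $\str\Phi\le n$.
\end{proof}

\subsection{The fundamental inequality}

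\begin{proposition}\label{prop:inequality}
Let $Y$ be a graded $B$-module with $b_2^N(Y)>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $(\mathrm S_\lambda)$ holds, then
$b_1^N(Y)\ge\lambda\,b_2^N(Y)+1$.
\item If the collective strength is at least $s>r$, then the inequality in
\textup{(i)} holds with $\lambda=(s-1)/r$, and
$b_1^N(Y)\ge\min\{s,2(s-r)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
We omit the superscript $N$ and use induction on $\dim Y_{\le N}$. Take
$Y_0$, $w$, $c$ from Lemma~\ref{lem:piece} and put $Y'=Y/Y_0$. Then
$\dim Y'_{\le N}<\dim Y_{\le N}$. Let $e_2$ and $e_1$ be the ranks, in
degrees at most $N$, of the connecting maps $H_2(Y')\to H_1(Y_0)$ and
$H_1(Y')\to H_0(Y_0)$. The long exact sequence gives
\[
  b_2(Y)=w+b_2(Y')-e_2,\qquad
  b_1(Y)=b_1(Y_0)-e_2+b_1(Y')-e_1,
\]
where $e_1\le c$ and $e_1\le b_1(Y')$. Hence, for every $\lambda\ge1$,
\begin{equation}\label{eq:step}
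  b_1(Y)-\lambda b_2(Y)\ \ge\
  \bigl(b_1(Y_0)-\lambda w-c\bigr)+\bigl(b_1(Y')-\lambda b_2(Y')\bigr).
\end{equation}
If $b_2(Y')=0$, then $e_2=0$, and we also have
\begin{equation}\label{eq:last}
  b_2(Y)=w,\qquad b_1(Y)\ge b_1(Y_0).
\end{equation}

For (i), condition $(\mathrm S_\lambda)$ gives $b_1(Y_0)\ge\lambda w+c$. If
$b_2(Y')=0$, the claim follows from \eqref{eq:last} and $c\ge1$. Otherwise
it follows from \eqref{eq:step} and the induction hypothesis.

For (ii) we may assume $k=\bar k$. By Lemma~\ref{lem:size}, part (i) applies
with $\lambda=(s-1)/r$, and $b_1(Y_0)\ge s$ and $w+c\le r+1$. So the first
bracket in \eqref{eq:step}, taken with $\lambda=1$, is at least
$s-r-1\ge0$. In the case \eqref{eq:last} we have
$b_1(Y)-b_2(Y)\ge s-r$. By induction, therefore,
\[
  b_1(Y)-b_2(Y)\ge s-r\qquad\text{whenever }b_2(Y)>0 .
\]
Now if $b_2(Y')=0$, then $b_1(Y)\ge s$ by \eqref{eq:last}. If $b_2(Y')>0$,
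then \eqref{eq:step} gives
\[
  b_1(Y)\ge b_2(Y)+(s-r-1)+(s-r)\ge2(s-r).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:free}
If $(\mathrm S)$ holds, then $f_1,\ldots,f_r$ are strongly free, and $B$ is a
graded coherent domain of global dimension two.
\end{corollary}

\begin{proof}
Since $H_1(B)=0$, Proposition~\ref{prop:inequality}(i) gives $b_2^N(B)=0$ for
all $N$, and Lemma~\ref{lem:tor} applies. Let $M\subseteq B_+$ be a left
ideal with $n$ homogeneous generators. Then $\dim H_1(B/M)\le n$, so
$\Tor_1^B(k,M)=H_2(B/M)$ is zero or has dimension less than $n$. Thus $M$ is
finitely presented. For $n=1$ it is free, so $B$ has no homogeneous zero
divisors and is a domain. Right ideals are treated in the same way, because
$(\mathrm S)$ is left--right symmetric.
\end{proof}

\subsection{The law of nullity}

\begin{theorem}[Local-to-global principle]\label{thm:local-global}
The following are equivalent.
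\begin{enumerate}[label=\textup{(\alph*)}]
\item The relations satisfy $(\mathrm S)$.
\item $B$ is a graded Sylvester domain.
\item For every $N$, every graded module $Y$ that is generated by the
coordinates of its cycles of degree at most $N$ has $\chi^N(Y)\le0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Under (a), the submodule of Lemma~\ref{lem:piece} satisfies
\begin{equation}\label{eq:chi-piece}
  \chi^N(Y_0)=c-b_1^N(Y_0)+w\le0 .
\end{equation}

(a)$\Rightarrow$(c). If $Y\ne0$ is as in (c), then $b_2^N(Y)>0$. The quotient
$Y/Y_0$ is again as in (c). Use \eqref{eq:chi-piece}, additivity, and
induction on $\dim Y_{\le N}$.

(c)$\Rightarrow$(a). Let $\Phi\equiv PQ\pmod J$ be a $w\times c$ relation
matrix, factored over $A_+$ with inner dimension $n$. Let
$L\subseteq A^{\oplus c}$ be generated by $I^{\oplus c}$ and the rows of $Q$,
and put $Y=A^{\oplus c}/L$. Write $\Phi_u=\sum_if_i\varepsilon_{ui}$ with
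$\varepsilon_{ui}\in k^c$. Since $J=RA_++A_+I$, there are homogeneous rows
$y_{ui}$ with constant terms $\varepsilon_{ui}$ such that
\[
  \sum_if_iy_{ui}\in A_+L=\bigoplus_jX_jL .
\]
This says that $z_u=\sum_if_i\otimes y_{ui}$ is a cycle of $Y$. Because
$\Phi$ is a relation matrix, the $z_u$ are linearly independent and the
$\varepsilon_{ui}$ span $k^c=Y/B_+Y$. So the coordinates of the $z_u$
generate $Y$. For large $N$ we get $0\ge\chi^N(Y)\ge c-n+w$.

(a)$\Rightarrow$(b). Let $PQ=0$ over $B$, with sizes $w\times n$ and
$n\times c$, and let $N$ exceed all row and column degrees. Let $K$ and $M$
be the kernel and the image of the map $B^{\oplus n}\to B^{\oplus c}$ given
by $Q$. By Corollary~\ref{cor:free}, $H_2$ vanishes on submodules of free
modules, and hence $H_1(K)=H_2(M)=0$. The rows of $P$ lie in $K_{\le N}$, so
\begin{equation}\label{eq:irkP}
  \irk P\le b_0^N(K)=\chi^N(K)=n-\chi^N(M).
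\end{equation}
If $b_2^N(B^{\oplus c}/M)>0$, replace $M$ by the preimage of the submodule
$Y_0$ of Lemma~\ref{lem:piece}. By \eqref{eq:chi-piece} this does not
increase $\chi^N$. After finitely many steps we reach a module
$M'\supseteq M$, generated in degrees at most $N$, with
\[
  \chi^N(M')\le\chi^N(M),\qquad b_1^N(M')=b_2^N(B^{\oplus c}/M')=0 .
\]
Thus $M'$ has $\chi^N(M')$ generators, and it contains the rows of $Q$.
Hence $\irk Q\le\chi^N(M)$. Together with \eqref{eq:irkP} this proves (b).

(b)$\Rightarrow$(a). Suppose that $\Phi\equiv PQ\pmod J$ violates
$(\mathrm S)$, so $n<w+c$, and choose such data with $w+c+n$ minimal. Since
$R\cap J=0$, we have $n\ge1$. Over $B$ we have $PQ=0$. We claim that, over
$B$,
\[
  \irk Q=\min\{n,c\},\qquad \irk P=\min\{n,w\}.
\]
The sum of these numbers exceeds $n$, which contradicts (b).

By symmetry it is enough to treat $Q$. Suppose that $Q\equiv Q_1Q_2\pmod I$
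with inner dimension $n'<\min\{n,c\}$. Then $\Phi\equiv P'Q_2\pmod J$, where
$P'=PQ_1$ has entries in $A_+$. Let $t$ be the rank of the constant term of
$Q_2$. A homogeneous square matrix with invertible constant term is
invertible over $A$. So we may permute the columns of $Q_2$ and $\Phi$, and
apply homogeneous row operations to $Q_2$, compensated in $P'$, to obtain
\[
  Q_2=\begin{pmatrix}1_t&E\\0&Q'\end{pmatrix}
\]
with $E$ and $Q'$ over $A_+$. Split $P'=(P_1\ P_2)$ and
$\Phi=(\Phi'\ \Phi'')$ accordingly. Then $P_1\equiv\Phi'\pmod J$, so $P_1$
has entries in $I$, and
\[
  \Phi''\equiv P_1E+P_2Q'\equiv P_2Q'\pmod J .
\]
Here $\Phi''$ is a $w\times(c-t)$ relation matrix, and the inner dimension
is $n'-t<c-t$. This is a smaller violation of $(\mathrm S)$, which proves
the claim.
\end{proof}

\begin{theorem}[Strength criterion]\label{thm:strength}
If the collective strength of $f_1,\ldots,f_r$ exceeds $r$, then
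$(\mathrm S)$ holds over $k$. In particular, the $f_i$ are strongly free,
and $B$ is a graded coherent Sylvester domain of global dimension two.
\end{theorem}

\begin{proof}
Condition $(\mathrm S)$ holds over $\bar k$ by Lemma~\ref{lem:size}.
Condition (c) of Theorem~\ref{thm:local-global} descends from $\bar k$ to
$k$. Now apply that theorem and Corollary~\ref{cor:free}.
\end{proof}

\begin{remark}[Sharpness]\label{rem:sharp}
Collective strength $r$ is not enough. For $r=1$ take $X_1^2$. For $r=2$ take
$[X_1,[X_1,X_2]]$ and $[X_2,[X_1,X_2]]$. Every nontrivial combination is, after
a change of variables, a multiple of $X_1^2X_2-2X_1X_2X_1+X_2X_1^2$, which
is not a product. So the collective strength is two. These relations are
not strongly free, since $1/(1-2t+2t^3)$ has a negative coefficient in
degree seven.
\end{remark}

\section{Consequences for pro-$p$ groups}\label{sec:groups}

Let $F$ be the free pro-$p$ group on $x_1,\ldots,x_d$, and let $G$ be its
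quotient by nontrivial relators $\rho_1,\ldots,\rho_r\in F^p[F,F]$. Identify
$\Fp[[F]]$ with $\Fp\langle\!\langle X_1,\ldots,X_d\rangle\!\rangle$ by
$x_j\mapsto1+X_j$. We give the variables arbitrary positive integer
degrees; degree one throughout corresponds to the Zassenhaus filtration.
The \emph{initial form} $f_i$ is the lowest homogeneous component of
$\hat f_i=\rho_i-1$. We use the preceding sections with $k=\Fp$, and we
continue to assume that the $f_i$ are independent modulo $J$.

\subsection{From graded to complete modules}

Put $\Lambda=\Fp[[G]]$, with maximal ideal $\mathfrak m$. For a compact
$\Lambda$-module $Y$, the formulas of \eqref{eq:complex}, with $\hat f_i$ in
place of $f_i$, define a complex
\[
  \widehat C(Y):\qquad Y^{\oplus r}\longrightarrow Y^{\oplus d}
  \longrightarrow Y .
\]
Write $H_i(Y)$ for its homology and $b_i(Y)$ for the dimensions, which may
be infinite. The proof of Lemma~\ref{lem:tor} shows that $\widehat
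C(\Lambda)$ begins a free resolution of the right module $\Fp$.

Let $Y$ be finitely generated. Let $Y^n$ be the product of $Y$ with the
ideal of power series of order at least $n$. These submodules have finite
codimension and zero intersection. The associated graded module $\gr Y$ is
a $B$-module generated in degree zero.

\begin{lemma}\label{lem:lift}
For every $N\ge0$ there is an integer $z_N$ with
$0\le z_N\le b_2^N(\gr Y)$ such that
\begin{equation}\label{eq:lift}
  b_1(Y)\ge b_1^N(\gr Y)-b_2^N(\gr Y)+z_N .
\end{equation}
Moreover $\liminf_Nz_N\ge b_2(Y)$, and $z_N=b_2^N(\gr Y)$ if $H_2(\gr Y)$
vanishes in degrees below $N$.
\end{lemma}

\begin{proof}
Filter $\widehat C(Y)$ by the subcomplexes
\[
  \widehat C^{\,n}:\qquad \bigoplus_iY^{n-\deg f_i}\longrightarrow
  \bigoplus_jY^{n-\deg X_j}\longrightarrow Y^n .
\]
The associated graded complex is $C(\gr Y)$. Put
$T=\widehat C(Y)/\widehat C^{\,N+1}$ and $z_N=\dim H_2(T)$. Passing to
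leading forms shows that $z_N\le b_2^N(\gr Y)$.

Every power series without constant term has the form $\sum_jX_ja_j$, so
$H_0(\widehat C^{\,N+1})=0$. Therefore $H_1(Y)\to H_1(T)$ is surjective,
and $\dim H_0(T)=b_0(Y)=b_0^N(\gr Y)$. The finite complex $T$ has Euler
characteristic $\chi^N(\gr Y)$. These facts give \eqref{eq:lift}.

A finite-dimensional subspace of $H_2(Y)$ injects into $H_2(T)$ for all large
$N$, which proves the claim about the limit. Finally, $H_2(T)$ contains the
cycles of $\gr Y$ of degree exactly $N$, and this gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:complete}
Let $Y$ be a finitely generated compact $\Lambda$-module with $b_2(Y)>0$. If
$(\mathrm S)$ holds, then $b_1(Y)\ge b_2(Y)+1$. If the collective strength is
at least $s>r$, then
\[
  b_1(Y)\ge\frac{s-1}{r}\,b_2(Y)+1,\qquad b_1(Y)\ge\min\{s,2(s-r)\}.
\]
\end{proposition}

\begin{proof}
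Let $\lambda=1$ in the first case and $\lambda=(s-1)/r$ in the second. For
large $N$ we have $b_2^N(\gr Y)\ge z_N>0$. By \eqref{eq:lift} and
Proposition~\ref{prop:inequality},
\[
  b_1(Y)\ge(\lambda-1)\,b_2^N(\gr Y)+1+z_N\ge\lambda z_N+1 .
\]
Let $N$ tend to infinity. For the last inequality, take instead the least
$N$ with $b_2^N(\gr Y)>0$. Then \eqref{eq:lift} reads
$b_1(Y)\ge b_1^N(\gr Y)$, and Proposition~\ref{prop:inequality}(ii) applies.
\end{proof}

\subsection{Closed subgroups}

\begin{theorem}\label{thm:groups}
Suppose that the initial forms satisfy $(\mathrm S)$. Then $G$ is mild,
$\cd G=2$, and every finitely generated closed subgroup $H\ne1$ has
$h^2(H)<h^1(H)$. If the collective strength is at least $s>r$, then
$(\mathrm S)$ holds,
\[
  (s-1)\,h^2(H)\le r\,\bigl(h^1(H)-1\bigr),
\]
and $H$ is free when $h^1(H)<\min\{s,2(s-r)\}$.
\end{theorem}

\begin{proof}
The initial forms are strongly free by Corollary~\ref{cor:free}, so $G$ is
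mild. Since $b_1(\Lambda)=0$, Proposition~\ref{prop:complete} gives
$b_2(\Lambda)=0$. Thus $\widehat C(\Lambda)$ is a minimal free resolution of
$\Fp$. It follows that $\cd G=2$ and $H_i(Y)=H_i(G,Y)$ for all $i$.

For the cyclic module $Y=\Fp[[G/H]]$, Shapiro's lemma identifies $H_i(Y)$
with $H_i(H,\Fp)$, the dual of $H^i(H,\Fp)$. A pro-$p$ group with $h^2=0$ is
free. The remaining statements now follow from
Proposition~\ref{prop:complete} and Theorem~\ref{thm:strength}.
\end{proof}

In particular, every such $H$ maps onto $\mathbb Z_p$. A Demushkin group of
rank $d\ge2$ has $r=1$ and $s=d$, and $H=G$ shows that both bounds are
attained.

\subsection{The completed group algebra}

Following Dicks--Sontag \cite{DS}, a nonzero ring is a \emph{Sylvester
domain} if $PQ=0$ implies $\irk P+\irk Q\le n$ for all matrices $P,Q$ of sizes
$w\times n$ and $n\times c$. Such a ring has a universal division ring of
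fractions.

\begin{theorem}\label{thm:complete}
If the initial forms have the same degree $m$ and satisfy $(\mathrm S)$, then
$\Lambda$ is a Sylvester domain.
\end{theorem}

\begin{proof}
Write $\chi=b_0-b_1+b_2$ when these numbers are finite. We begin with two
observations.

First, let $M$ be a finitely generated submodule of $\Lambda^{\oplus c}$. Then
$H_2(M)=0$ and $H_1(M)=H_2(\Lambda^{\oplus c}/M)$. By
Proposition~\ref{prop:complete},
$b_1(M)\le b_1(\Lambda^{\oplus c}/M)\le b_0(M)$. So $M$ is finitely presented
and $\chi(M)\ge0$.

Second, let $Y$ be finitely presented and generated by the coordinates of
its cycles. Reducing these coordinates modulo $Y^1$ gives cycles of $\gr Y$
of degree $m$, whose coordinates generate $\gr Y$. For large $N$,
Lemma~\ref{lem:lift} and Theorem~\ref{thm:local-global}(c) give
$\chi(Y)\le\chi^N(\gr Y)\le0$.

Now let $PQ=0$, and let $M_0\subseteq\Lambda^{\oplus c}$ be generated by the
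rows of $Q$. The argument for \eqref{eq:irkP} gives
$\irk P\le n-\chi(M_0)$. It remains to find a submodule of
$\Lambda^{\oplus c}$ that contains $M_0$ and has at most $\chi(M_0)$ generators.

Define $M_{j+1}/M_j$ to be the submodule of $\Lambda^{\oplus c}/M_j$ generated
by the coordinates of all cycles. By the first observation, every $M_j$ is
finitely presented. By the second, $\chi(M_{j+1})\le\chi(M_j)$. The map
$H_1(M_j)\to H_1(M_{j+1})$ is zero, since it identifies with
$H_2(\Lambda^{\oplus c}/M_j)\to H_2(\Lambda^{\oplus c}/M_{j+1})$. Dually, the
restriction
\begin{equation}\label{eq:ext}
  \Ext^1_\Lambda(M_{j+1},\Fp)\longrightarrow\Ext^1_\Lambda(M_j,\Fp)
\end{equation}
is zero. Let $M_\infty$ be the closure of the union of the $M_j$.

Suppose that the image of $M_j$ in $M_\infty/\mathfrak mM_\infty$ has dimension
$t$. Choose a continuous homomorphism $M_\infty\to\Fp^{\oplus t}$ that is
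surjective on $M_j$. By \eqref{eq:ext}, any homomorphism
$M_{j'+1}\to(\Lambda/\mathfrak m^a)^{\oplus t}$ lifts to
$(\Lambda/\mathfrak m^{a+1})^{\oplus t}$ after restriction to $M_{j'}$.
Starting from $M_{j+a}$, we see that $M_j\to\Fp^{\oplus t}$ lifts modulo
$\mathfrak m^{a+1}$ for every $a$. The sets of lifts are finite, so there is a
lift $M_j\to\Lambda^{\oplus t}$. It is surjective by Nakayama's lemma. Hence
$M_j\simeq\Lambda^{\oplus t}\oplus M'$, and $\chi(M')\ge0$ gives
$t\le\chi(M_j)\le\chi(M_0)$.

This holds for all $j$, so $\dim M_\infty/\mathfrak mM_\infty\le\chi(M_0)$. By
Nakayama's lemma for compact modules, $M_\infty$ is the required submodule.
\end{proof}

\subsection{The criterion in terms of Massey products}

Give all variables degree one. Suppose that the presentation is minimal, with
$r=h^2(G)$, and that its relators lie in the $m$-th Zassenhaus subgroup,
$m\ge2$. The $m$-fold Massey product is then a multilinear map
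$H^1(G,\Fp)^m\to H^2(G,\Fp)$. Its values against the relators are, up to a
global sign, the coefficients of the $\hat f_i$ in degree $m$
\cite[Theorem~1.2.6]{Vogel04}. Extend scalars to $\overline{\mathbb F}_p$, and
for a linear form $e$ on $H^2$ let $M_e$ be the resulting scalar-valued
multilinear form. Its strength is the least number of summands of the shape
\[
  a(v_1,\ldots,v_\ell)\,b(v_{\ell+1},\ldots,v_m),\qquad 1\le\ell<m,
\]
needed to write it, where $\ell$ may vary from one summand to the next.

\begin{corollary}\label{cor:massey}
If $M_e$ has strength at least $s>h^2(G)$ for every $e\ne0$, then all
conclusions of Theorem~C hold.
\end{corollary}

\begin{proof}
No $M_e$ with $e\ne0$ vanishes. So the degree-$m$ parts of the $\hat f_i$ are
linearly independent and are the initial forms, and their collective
strength is at least $s$. Apply Theorems~\ref{thm:groups}
and~\ref{thm:complete}.
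\end{proof}

\begin{remark}[Computing the strength]\label{rem:computing}
For $m=2$ the strength of $M_e$ is its rank. For $m=3$ every summand has a
linear factor in the first or the last argument. So the strength is the least
value of $\codim U+\codim W$ over subspaces with $M_e(U,\,\cdot\,,W)=0$. In
general the strength is at least the codimension of
\[
  \{(v_2,\ldots,v_m):M_e(\,\cdot\,,v_2,\ldots,v_m)=0\},
\]
because this variety contains the common zeros of the factors $b$. That
codimension is the geometric rank of \cite{KMZ}.
\end{remark}

\section{Galois groups with restricted ramification}\label{sec:galois}

\subsection{Cyclotomic fields}

Let $p$, $i$ and $G$ be as in Theorem~D. We use the following facts from
\cite[\S\S1, 2 and 5]{MS}. The space $H^2(G,\Fp)$ has dimension $i$, and it has
one coordinate for each irregular pair $(p,\kappa)$, where $\kappa$ is even
and $2\le\kappa\le p-3$. Write $\langle\,,\,\rangle_\kappa$ for the
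corresponding coordinate of the cup product. Kummer theory attaches to the
cyclotomic $p$-units classes $\eta_a\in H^1(G,\Fp)$, indexed by the odd
residues $a$ modulo $p-1$. They satisfy
\[
  \langle\eta_a,\eta_b\rangle_\kappa=0\quad\text{unless }a+b\equiv\kappa
  \pmod{p-1},
\]
and by definition $e_{a,\kappa}=\langle\eta_a,\eta_{\kappa-a}\rangle_\kappa$.

\begin{proof}[Proof of Theorem~D]
Take scalars $\xi_\kappa\in\overline{\mathbb F}_p$, not all zero, and consider
the matrix
\[
  \Bigl(\sum_\kappa\xi_\kappa\langle\eta_a,\eta_b\rangle_\kappa\Bigr)_{a,b}.
\]
Different indices $\kappa$ contribute to different entries. Hence at least
$\nu$ rows are nonzero, while each column has at most $i$ nonzero entries. A
set of columns spanning the column space must have a nonzero entry in every
nonzero row. The rank is therefore at least $s=\lceil\nu/i\rceil$. Since
$s\ge2i$, we have $s>i$ and $\min\{s,2(s-i)\}=s$. The first assertion follows
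from Corollary~\ref{cor:massey}.

For $p=37$ we have $i=1$, $\kappa=32$ and $h^1(G)=20$. The cup product is an
alternating form, and the two eigenspaces of complex conjugation are
orthogonal for it. McCallum and Sharifi computed the block containing the
$\eta_a$ up to a scalar and proved that the scalar is nonzero
\cite[\S\S5, 7 and 8]{MS}. Sixteen of the eighteen values $e_{a,32}$ are
nonzero, so this block has rank $16$. The other block is nonzero by
\cite[Proposition~4.2]{MS}, so it has rank at least two.
Corollary~\ref{cor:massey} applies with $s=18$.
\end{proof}

Thus any seventeen Frobenius elements generate a free pro-$37$ subgroup of
this group, which itself has twenty generators and is not free.

\subsection{The boundary case of class field towers}\label{subsec:towers}

Proposition~\ref{prop:inequality}(i), applied to $Y=k$, shows that
$(\mathrm S)$ implies $d\ge r+1$. Let $K\ne\mathbb Q(\sqrt{-3})$ be imaginary
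quadratic, of $p$-class rank $d\ge2$ for an odd prime $p$. Its tower group
$G_\varnothing(K)(p)$ has $d$ generators and $d$ relations, which is one
relation too many.

The group with one relation fewer can also be a Galois group. Suppose that $p$
splits in $K$, let $\mathfrak p\mid p$, and suppose that some generator of the
$p$-th power of an ideal is not a $p$-th power in $K_{\mathfrak p}$. By
Shafarevich's formulas \cite[\S10.7]{NSW}, the group $G_{\{\mathfrak p\}}(K)(p)$
has $d$ generators and at most $d-1$ relations. The tower group is its quotient
by one inertia element. Hence $G_{\{\mathfrak p\}}(K)(p)$ is defined by $d-1$
members of a minimal system of relators of the tower group.

The strength of their cubic forms can be read off from the secondary norm
operators $D_x\colon\Cl(K)[p]\to\Cl(K)/p$ of \cite{Vogel26}. By Theorem~A of
that paper and Remark~\ref{rem:computing}, the form belonging to
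$e\in\Cl(K)[p]\otimes\overline{\mathbb F}_p$ has strength
\[
  \min\bigl\{\codim U+\codim W:\ (D_x+D_z-D_{x+z})(e)=0
  \text{ for all }x\in U,\ z\in W\bigr\}.
\]
If this number equals $d$ for every nonzero $e$ in the hyperplane belonging to
those $d-1$ relators, then Theorem~C applies to $G_{\{\mathfrak p\}}(K)(p)$.
The last relation is beyond the method: Theorem~\ref{thm:groups} produces
quotients isomorphic to $\mathbb Z_p$, and a tower group has none.

\end{document}
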